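\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=1.4in, bottom=1.4in, left=1.25in, right=1.25in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\id}{id}
\def\an{\mathrm{an}}\def\ad{\mathrm{ad}}\def\rh{\mathrm{rh}}
\def\oo{\circ\circ}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cH{\mathcal{H}}\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}\def\cT{\mathcal{T}}\def\cX{\mathcal{X}}
\def\bbA{\mathbb{A}}\def\bbP{\mathbb{P}}\def\bbN{\mathbb{N}}
\def\fm{\mathfrak{m}}\def\fa{\mathfrak{a}}\def\fb{\mathfrak{b}}\def\fn{\mathfrak{n}}
\def\ra{\rightarrow}\def\lra{\longrightarrow}

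\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmrk}[defn]{Remark}
\newtheorem{nota}[defn]{Notation}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}

\title{Integral Hodge cohomology without semistable reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over an algebraically closed non-archimedean field of any characteristic. We consider the sheaves of differential forms of K\"ahler seminorm less than $1$ on its analytification. We prove that their cohomology is almost finitely presented and satisfies the K\"unneth formula and almost Poincar\'e duality, with no assumption on the models of $X$. In particular the groups $H^i(X,\cO^+)$, taken in the analytic topology, are almost finitely presented. As an application, Hodge cohomology carries canonical norms for which Serre duality is an isometry.
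\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Integral Hodge cohomology with a model}
Let $C$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value. Let $O$ be its valuation ring, $\fm$ the maximal ideal and $\pi\in\fm$ a nonzero element. Let $X$ be a connected smooth projective variety of dimension $d$ over $C$.

If $X$ has a semistable model $\cX$ over $O$, then its Hodge cohomology has the integral form $R\Gamma(\cX,\Omega^j_{\log})$. These complexes are perfect and satisfy Poincar\'e duality. In positive residue characteristic, however, the existence of a semistable or even log smooth model is a well-known open problem.

For $j=0$ there is a substitute which involves no model, namely the cohomology of the sheaf $\cO^+$ of functions bounded by $1$ on the adic space $X^{\ad}$. Bartenwerfer \cite{Bar79} showed that its higher cohomology on a smooth affinoid is killed by a power of $\pi$, and van der Put \cite{vdP82} proved vanishing theorems on polydiscs. Lattices in $H^i(X,\cO_X)$ are the subject of recent work of Merici-R\"ulling-Saito \cite{MRS26}. Bartenwerfer's theorem bounds the exponent of the torsion of $H^i(X^{\ad},\cO^+)$, but it leaves open whether this torsion is finite in any sense. For instance it allows the module $(O/\pi)^{\oplus\bbN}$. We know of no stronger bound for general $X$, and of no duality theorem.

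\subsection{Integral Hodge cohomology without a model}
Temkin \cite{Tem16} attaches to each point $x$ of the Berkovich space $X^{\an}$ a \emph{K\"ahler seminorm} $\|\cdot\|_x$ on differential forms. It is the largest seminorm such that $\|f_0\,df_1\wedge\cdots\wedge df_j\|_x\leq |f_0\cdots f_j(x)|$.

\begin{defn}
Let $\Omega^{j,\oo}\subset\Omega^j_{X^{\an}}$ be the sheaf of forms whose K\"ahler seminorm is $<1$ at every point. The \emph{integral Hodge cohomology} of $X$ is
$$
M^j(X):=R\Gamma(X^{\an},\Omega^{j,\oo}).
$$
\end{defn}

An $O$-module is \emph{almost finitely presented} if multiplication by each $\varepsilon\in\fm$ factors through a finitely presented module. A map of complexes is an \emph{almost isomorphism} if $\fm$ kills the cohomology of its cone. The purpose of this article is to prove:

\begin{thm}\label{thm1}
Let $X$ and $Y$ be connected smooth projective varieties over $C$, and let $d=\dim X$.
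\begin{enumerate}[{\normalfont (i)}]
\item The $O$-modules $H^i(X^{\an},\Omega^{j,\oo})$ are almost finitely presented.
\item The exterior product is an isomorphism
$$
\bigoplus_{a+b=j}M^a(X)\otimes^L_O M^b(Y)\xrightarrow{\ \sim\ } M^j(X\times Y).
$$
\item The Serre trace maps $H^d(X^{\an},\Omega^{d,\oo})$ into $O$, and induces almost isomorphisms
$$
M^j(X)\lra R\Hom_O(M^{d-j}(X),O)[-d].
$$
\end{enumerate}
\end{thm}

\begin{cor}\label{cor1}
The $O$-modules $H^i(X^{\ad},\cO^+)$ are almost finitely presented.
\end{cor}

This settles the finiteness problem for projective varieties in the sense of almost mathematics. We do not prove that $H^i(X^{\ad},\cO^+)$ is finitely generated, because our method does not see modules killed by $\fm$. We also do not treat non-algebraic proper rigid spaces.

\subsection{Relation to semistable models}
When a semistable model exists we recover the usual theory, cf.\ \ref{semistablesec}.

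\begin{thm}\label{thm2}
If $\cX$ is a proper semistable model of $X$, then
$$
M^j(X)\cong \fm\otimes_O R\Gamma(\cX,\Omega^j_{\log}),
$$
compatibly with the maps to $R\Gamma(X,\Omega^j)$.
\end{thm}

In particular the image of $H^i(\cX,\Omega^j_{\log})$ in $H^i(X,\Omega^j)$ does not depend on $\cX$. For the de Rham cohomology of $p$-adic varieties, an independence statement of this kind was obtained by \v{C}esnavi\v{c}ius-Koshikawa \cite{CK19} under a torsion-freeness assumption.

\subsection{Relation to norms on Hodge cohomology}
Let $\Lambda^{i,j}$ be the image of $H^i(X^{\an},\Omega^{j,\oo})$ in $H^i(X,\Omega^j)$. For $a\in H^i(X,\Omega^j)$ set $\|a\|=\inf\{|c| : c\in C^\times,\ a\in c\Lambda^{i,j}\}$.

\begin{cor}\label{cor2}
This is a norm on $H^i(X,\Omega^j)$. Serre duality identifies it with the dual of the norm on $H^{d-i}(X,\Omega^{d-j})$. Every algebraic correspondence with integer coefficients acts by an operator of norm $\leq 1$.
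\end{cor}

\subsection{Obstructions to adapting known finiteness proofs}
Suppose that the residue characteristic is $p>0$. An alteration $X'\ra X$ with a good model is of little help for torsion, since its degree may be divisible by $p$.

For $p$-adic $C$, Scholze \cite{Sch13} proved that the \emph{\'etale} cohomology of $\cO^+/p$ is almost finitely generated, and Zavyalov \cite{Zav25} proved a duality theorem for it. These results rest on computations in perfectoid covers. Our sheaves do not satisfy descent along such covers. Indeed, since $\dlog f=p\dlog f^{1/p}$, the K\"ahler seminorm of an algebraically closed field is identically zero on forms of positive degree.

\subsection{Proof strategy for the K\"unneth formula}
Parts (i) and (iii) of Theorem \ref{thm1} are deduced from part (ii) by the classical argument with the class of the diagonal. This class is integral because logarithmic forms have seminorm $\leq 1$. The K\"unneth formula can be checked over each point of the topological product $X^{\an}\times Y^{\an}$, and there it becomes the following statement. We write $L^\circ$ for the valuation ring of a valued field $L$.

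\begin{thm}\label{thm3}
Let $K$ and $L$ be valued fields over $C$. Then $K^\circ\otimes_O L^\circ$ is acyclic in the sense of \ref{defacyclic}.
\end{thm}

We first compute the cohomology of an annulus over an arbitrary valued field, by means of a Cauchy integral. Stable reduction of curves then gives Theorem \ref{thm3} for algebraically closed $L$. Fibering by curves in this way goes back to \cite{vdP82}.

The main step is the descent to a general $L$. Let $T$ be the valuation ring of a large extension of $L$. We do not know that $L^\circ$ is a limit of algebras with good singularities. But along the graph of $L^\circ\ra T$, the ring $L^\circ\otimes_O T$ agrees to any given order $N$ with a union of polynomial rings over $T$. We show that the restriction of a cohomology class to the graph only depends on a neighborhood of finite order. This order is controlled by the number of equations of the graph up to integral closure, which stays bounded as $N$ grows.

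\subsection{Outline}
Section \ref{sec2} contains the estimates on K\"ahler seminorms. In Section \ref{sec3} we attach cohomology groups to every $O$-algebra. Annuli and algebraically closed fields are handled in Section \ref{sec4}, and Theorem \ref{thm3} is proved in Section \ref{sec5}. The global results are deduced in Section \ref{sec6}.

\bigskip

\textbf{Notation.}
A \emph{valued field} is an extension of $C$ with a real absolute value extending that of $C$. It need not be complete. Unlabeled tensor products and differentials are taken over $O$, and $\Omega^*=\bigoplus_j\Omega^j$. The ideal $\fm$ is flat and $\fm\otimes\fm=\fm$. For a complex $N$ of $O$-modules we put
$$
\overline{N}:=N\otimes^L C/\fm .
$$
On compact Hausdorff spaces we freely use proper base change, and the compatibility of sheaf cohomology with filtered colimits of sheaves and cofiltered limits of spaces \cite[Ch.~II, IV]{Bre97}.

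\section{Some general estimates for K\"ahler seminorms}\label{sec2}
\numberwithin{defn}{subsection}

\subsection{Valued fields}
We rely on the following theorem of Gabber and Ramero.

\begin{thm}[{\cite[6.5.8, 6.5.20, 6.5.21]{GR03}}]\label{GR}
Let $W_0\ra W$ be an injective local map of valuation rings, of any rank, and assume that the fraction field of $W_0$ is algebraically closed. Then the cotangent complex of $W/W_0$ is a flat $W$-module placed in degree $0$.
\end{thm}

Taking for $W_0$ one of $O$, $C$, $O/\fm$, we see that $\Omega^j_W$ is flat over $W$ for every valuation ring $W$ which is an $O$-algebra.

\begin{defn}
Let $L$ be a valued field and $\eta\in\Omega^j_L$. The \emph{K\"ahler seminorm} $\|\eta\|$ is the infimum of $\max|f_0\cdots f_j|$ over all expressions of $\eta$ as a finite sum of terms $f_0\,df_1\wedge\cdots\wedge df_j$.
\end{defn}

We have $\|\eta\wedge\eta'\|\leq\|\eta\|\,\|\eta'\|$ and $\|\dlog f\|\leq 1$. The seminorm does not increase under extensions of valued fields.

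\begin{lem}\label{ball}
We have $\{\eta\in\Omega^j_L:\|\eta\|<1\}=\fm\,\Omega^j_{L^\circ}$, and the quotient of $\Omega^j_L$ by this submodule is $\Omega^j_{L^\circ}\otimes C/\fm$. Completing $L$ changes neither this quotient nor the seminorm of a form.
\end{lem}

\begin{proof}
By \ref{GR}, $\Omega^j_{L^\circ}$ is a submodule of $\Omega^j_L=\Omega^j_{L^\circ}\otimes C$. Its elements have seminorm $\leq 1$. Conversely, suppose that $|f_0\cdots f_j|<1$. As $|C^\times|$ is dense, we can rescale the $f_i$ by constants of product $1$ so that $f_0\in\fm L^\circ$ and $f_1,\dots,f_j\in L^\circ$. This proves the first sentence. The quotient only depends on the rings $L^\circ/\pi^n$, and the seminorm is recovered from its open unit ball by scaling.
\end{proof}

\subsection{Traces}
For a finite \'etale algebra $E$ over a ring $F$ we have $\Omega^j_E=E\otimes_F\Omega^j_F$, whence a trace map $\Tr:\Omega^j_E\ra\Omega^j_F$.

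\begin{lem}\label{trace}
Let $F$ be a valued field and $E/F$ a finite separable extension. For $\eta\in\Omega^j_E$ we have
$$
\|\Tr\eta\|\leq\max_y\|\eta\|_y,
$$
where $y$ runs through the extensions to $E$ of the absolute value of $F$.
\end{lem}

\begin{proof}
By scaling, it is enough to show that $\Tr\eta\in\Omega^j_{F^\circ}$ when the maximum is $<1$. Let $B$ be the integral closure of $F^\circ$ in $E$. Its localizations at maximal ideals are the valuation rings of the $y$. So $\Omega^j_B$ is torsion-free, and it contains $\eta$ by \ref{ball}. Hence $\eta$ comes from $\Omega^j_{B_0}$ for a finite $F^\circ$-subalgebra $B_0\subset B$ which spans $E$. The $F^\circ$-module $B_0$ is free.

As in Lipman's approach to traces \cite{Lip87}, we use the transfer in Hochschild homology over $O$:
$$
\Omega^j_{B_0}\lra HH_j(B_0)\lra HH_j(F^\circ)=\Omega^j_{F^\circ}.
$$
The equality follows from \ref{GR} and the Hochschild-Kostant-Rosenberg filtration, whose graded pieces are the shifted derived exterior powers of the cotangent complex \cite[\S 2.2]{BMS19}. After inverting $\pi$, the composite is $\Omega^*_F$-linear and is the field trace in degree $0$. So it becomes $\Tr$.
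\end{proof}

\subsection{Gauss norms}
Let $L$ be a complete valued field and $r>0$. Give $L(z)$ the Gauss norm with $|z|=r$. We have
$$
\Omega^{j+1}_{L(z)}=\big(\Omega^{j+1}_L\otimes_L L(z)\big)\oplus\big(\Omega^j_L\otimes_L L(z)\big)\wedge dz .
$$
Define $\Res_r:\Omega^{j+1}_{L(z)}\ra\Omega^j_L$ to be zero on the first summand, and to send $\theta\wedge f\,dz$ to $\theta$ times the sum of the residues of $f\,dz$ in the disc $|z|<r$.

\begin{lem}\label{gauss}
\begin{enumerate}[{\normalfont (i)}]
\item For a finite sum $\eta=\sum_{n\in\mathbb{Z}} z^n(\theta_n+\theta'_n\wedge\dlog z)$ with $\theta_n\in\Omega^j_L$ and $\theta_n'\in\Omega^{j-1}_L$, we have $\|\eta\|=\max_n r^n\max(\|\theta_n\|,\|\theta'_n\|)$.
\item We have $\|\Res_r\eta\|\leq\|\eta\|$ for all $\eta\in\Omega^{j+1}_{L(z)}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Denote the right side by $\|\eta\|'$. Clearly $\|\eta\|\leq\|\eta\|'$, and $\|\cdot\|'$ is submultiplicative. The usual proof of Gauss's lemma gives $\|g\eta\|'=|g|\,\|\eta\|'$ for $g\in L[z^{\pm1}]$, so $\|\cdot\|'$ extends to $\Omega^*_{L(z)}$. We have $\|dg\|'\leq|g|$ for Laurent polynomials, hence for all $g\in L(z)$. Therefore $\|f_0\,df_1\wedge\cdots\wedge df_j\|'\leq|f_0\cdots f_j|$, which gives $\|\cdot\|'\leq\|\cdot\|$.

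(ii) Write $\eta$ as a sum as in (i) divided by a polynomial. By (i) we are reduced to the inequality $|\Res_r(f\dlog z)|\leq|f|$ for $f\in L(z)$. This is Cauchy's inequality for the constant term of the Laurent expansion of $f$ on the circles $|z|=r'$, as $r'$ increases to $r$.
\end{proof}

\section{The cohomology of an $O$-algebra}\label{sec3}

\subsection{The sheaves $\cT^j$}
Let $Y$ be a quasi-compact separated $O$-scheme. Let $\cM(Y)$ be the set of pairs $x$ consisting of a point of $Y_C$ and a structure of valued field on its residue field $k(x)$, such that $\Spec k(x)\ra Y$ extends to $\Spec k(x)^\circ$. With the Berkovich topology it is a compact Hausdorff space. For $Y=\Spec R$ we write $\cM(R)$. This is the space of multiplicative seminorms on $R[1/\pi]$ which extend the absolute value of $C$ and are bounded by $1$ on $R$.

Let $\cA^j$ be the inverse image of the Zariski sheaf $\Omega^j_{Y_C}$ under the continuous map $\cM(Y)\ra Y_C$. For a germ $\eta\in\cA^j_x$, let $\|\eta\|_x$ be the K\"ahler seminorm of its image in $\Omega^j_{k(x)}$.

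\begin{lem}\label{usc}
For a local section $\eta$ of $\cA^j$, the function $x\mapsto\|\eta\|_x$ is upper semicontinuous.
\end{lem}

\begin{proof}
The kernel of $\cA^j_x\ra\Omega^j_{k(x)}$ is generated by the terms $f_0\,df_1\wedge\cdots\wedge df_j$ in which some $f_i$ vanishes at $x$. So if $\|\eta\|_x<r$, then near $x$ the form $\eta$ is a sum of terms with $|f_0\cdots f_j(x)|<r$. These inequalities persist in a neighborhood of $x$.
\end{proof}

\begin{defn}
Let $\cB^j\subset\cA^j$ be the subsheaf of forms of seminorm $<1$. Set
$$
\cT^j:=\cA^j/\cB^j,\qquad \cH^j(Y):=R\Gamma(\cM(Y),\cT^j).
$$
\end{defn}

By \ref{usc} and \ref{ball} the stalks are
\begin{equation}\label{stalk}
\cT^j_x=\Omega^j_{k(x)^\circ}\otimes C/\fm .
\end{equation}
The complex $\cH^j(Y)$ is contravariant in $Y$. If $R=\varinjlim R_\lambda$ is a filtered colimit, then $\cM(R)=\varprojlim\cM(R_\lambda)$, and (\ref{stalk}) gives $\cH^j(R)=\varinjlim\cH^j(R_\lambda)$. If $R\ra R'$ induces $\varphi:\cM(R')\ra\cM(R)$, then $\varphi^{-1}(x)=\cM(k(x)^\circ\otimes_RR')$, with the same residue fields. Thus
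\begin{equation}\label{fiber}
(R\varphi_*\cT^j)_x=\cH^j(k(x)^\circ\otimes_RR').
\end{equation}

\subsection{Acyclic algebras}

\begin{defn}\label{defacyclic}
\begin{itemize}
\item An $O$-algebra $R$ is \emph{acyclic} if the natural map $\Omega^j_R\otimes C/\fm\ra\cH^j(R)$ is a quasi-isomorphism for all $j$.
\item A map of $O$-algebras $Z\ra Z'$ \emph{satisfies base change} if $\Omega^*_{Z'}$ is flat over $\Omega^*_Z$ and, for every $Z$-algebra $R$ and every $i$,
$$
H^i\cH^*(R)\otimes_{\Omega^*_Z}\Omega^*_{Z'}\xrightarrow{\ \sim\ }H^i\cH^*(R\otimes_ZZ').
$$
\end{itemize}
\end{defn}

For example, $L^\circ$ is acyclic for every valued field $L$, as $\cM(L^\circ)$ is a point. The base change property is stable under composition and under filtered colimits in $Z'$.

\begin{lem}\label{criterion}
Suppose that $\Omega^*_{Z'}$ is flat over $\Omega^*_Z$. Then $Z\ra Z'$ satisfies base change if and only if $L^\circ\otimes_ZZ'$ is acyclic for every valued field $L$ and every map of $O$-algebras $Z\ra L^\circ$.
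\end{lem}

\begin{proof}
We always have $\Omega^*_{R\otimes_ZZ'}=\Omega^*_R\otimes_{\Omega^*_Z}\Omega^*_{Z'}$, so the condition is necessary. If it holds, then by (\ref{stalk}) and (\ref{fiber}) the map $\cT^*\otimes_{\Omega^*_Z}\Omega^*_{Z'}\ra R\varphi_*\cT^*$ is an isomorphism on $\cM(R)$. A flat module is a filtered colimit of finite free modules, so tensoring with it commutes with cohomology.
\end{proof}

\begin{lem}\label{etale}
\'Etale maps satisfy base change. In particular acyclicity is an \'etale local property.
\end{lem}

\begin{proof}
Let $R$ be an \'etale $L^\circ$-algebra. Its local rings at the finitely many primes containing $\pi$ are valuation rings of rank one, and they are the rings $k(x)^\circ$ for $x\in\cM(R)$. Moreover $R/\pi^n=\prod_xk(x)^\circ/\pi^n$. So $R$ is acyclic, and \ref{criterion} applies.
\end{proof}

\subsection{An alternative description of $\cH^j$}\label{rhsec}
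The \emph{rh topology} on the separated finitely presented schemes over a ring is generated by Zariski covers and abstract blow-ups. We use the following standard facts, cf.\ \cite{GK15} and \cite[\S 2]{EHIK21}. Call a functor on algebras \emph{finitary} if it commutes with filtered colimits.
\begin{itemize}
\item A presheaf of complexes which vanishes on $\emptyset$ satisfies rh descent if and only if it takes Zariski squares and abstract blow-up squares to homotopy cartesian squares.
\item The rh cohomology of a finitary presheaf is finitary, and is insensitive to nilpotents.
\item Valuation rings form a conservative family of points. The stalk of a finitary presheaf at a valuation ring $W$, and its rh cohomology on $\Spec W$, are both its value on $W$.
\end{itemize}
For the study of differential forms in such topologies by means of valuation rings, see \cite{HK18}.

\begin{prop}\label{rhcomp}
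For every $O$-algebra $R$ there is a natural isomorphism
$$
\overline{R\Gamma_{\rh}(\Spec R,\Omega^j)}\cong\cH^j(R),
$$
compatible with multiplication by forms on $R$.
\end{prop}

\begin{proof}
We check that $\cH^j$ satisfies rh descent. A cover of $Y$ by two quasi-compact opens gives a cover of $\cM(Y)$ by two closed subsets, and we use the Mayer-Vietoris sequence. Next let $Y'\ra Y$ be proper and an isomorphism outside a closed subscheme $Z$, with preimage $Z'$. By proper base change we may work over a point $x\in\cM(Y)$. If $x\in\cM(Z)$, then $\cM(Y')$ and $\cM(Z')$ have the same fiber over $x$. If not, the fiber of $\cM(Z')$ is empty, and that of $\cM(Y')$ is one point with residue field $k(x)$, by the valuative criterion. In both cases the square is cartesian by (\ref{stalk}).

Since $\cH^j$ is finitary and bounded below, it remains to show that $\overline{\Omega^j_W}\ra\cH^j(W)$ is an isomorphism for each valuation ring $W$ over $O$. If $\pi$ is zero or invertible in $W$, both sides vanish. Otherwise $\cM(W)$ is a single point $x$, and $k(x)^\circ$ is the localization of $W'=W/\bigcap_n\pi^nW$ at the radical of $\pi$. Now $\Omega^j_W$ is $O$-flat, $W/\pi^n=W'/\pi^n$, and $\fm$ kills $k(x)^\circ/W'$. So both sides equal $\Omega^j_{k(x)^\circ}\otimes C/\fm$.
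\end{proof}

\section{The cohomology of annuli}\label{sec4}

\subsection{The Cauchy decomposition}
Let $K$ be a complete valued field, $q\in K[t]$ a polynomial with $q'\neq0$, and $r>0$. Assume that exactly one point $y\in\bbA^{1,\an}_K$ is mapped by $q$ to the Gauss point of radius $r$. Set $U=\{|q|<r\}$. Its closure is contained in $U\cup\{y\}$.

\begin{prop}\label{cauchy}
Every $\omega\in\Omega^j_{K(t)}$ can be written $\omega=\omega_1-\omega_2$, where $\omega_1$ is regular and of seminorm $\leq\|\omega\|_y$ at every point of $U\cup\{y\}$, and the same holds for $\omega_2$ at every point of $\bbA^{1,\an}_K\setminus U$.
\end{prop}

\begin{proof}
Let $s$ be a second variable and $z=q(s)$. Choose a monic $h\in K[z]$ such that, over $\{h\neq0\}$, the map $q$ is \'etale and $\omega(s)$ is regular. Using the trace from $K(t,s)$ to $K(t,z)$, set
$$
\Xi:=\Tr\big(\omega(s)\wedge\dlog(s-t)\big)\in\Omega^{j+1}_{K(t,z)}.
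$$
Since $s-t$ divides $z-q(t)$, the form $(z-q(t))\,\Xi$ is regular over $\{h\neq0\}$. After replacing $h$ by a power, the component of $\Xi$ which involves $dz$ is therefore
$$
\frac{\xi}{(z-q(t))\,h(z)}\wedge dz,\qquad \xi\in\Omega^j_{K[t]}[z].
$$
Its residue at $z=q(t)$ is $\omega(t)$. Indeed, \'etale locally at the generic point of this divisor only the branch $s=t$ contributes a pole, and there $\dlog(s-t)$ and $\dlog(z-q(t))$ differ by a regular form.

Factor $h=h_1h_2$ over $K$ into monic polynomials whose roots have absolute value $<r$ and $\geq r$ respectively. Let $\omega_1$ be the sum of the residues at the roots of $(z-q(t))h_1$, and $\omega_2$ the sum of the residues at the roots of $h_1$. Then $\omega=\omega_1-\omega_2$. Recall that if $g_1,g_2$ are comaximal monic polynomials over a ring, the sum of the residues of $z^n dz/g_1g_2$ at the roots of $g_1$ lies in that ring and commutes with base change. Hence
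$$
\omega_1\in\Omega^j_{K[t]}[1/h_2(q(t))],\qquad\omega_2\in\Omega^j_{K[t]}[1/h_1(q(t))],
$$
which proves the regularity assertions.

Let $x\in\bbA^{1,\an}_K$, let $L$ be the completion of $k(x)$, and give $L(z)$ the Gauss norm of radius $r$. The pullback of $\Xi$ along $K[t]\ra L$ is
$$
\Xi_L=\Tr_{L(s)/L(z)}\big(\omega(s)\wedge\dlog(s-t(x))\big).
$$
By construction, $\Res_r\Xi_L$ is the image of $\omega_1$ in $\Omega^j_L$ if $x\in U$, and that of $\omega_2$ otherwise. Every extension to $L(s)$ of the absolute value of $L(z)$ restricts to $y$ on $K(s)$. So \ref{gauss} and \ref{trace} give
$$
\|\Res_r\Xi_L\|\leq\|\Xi_L\|\leq\|\omega\|_y.
$$
Finally, the bound for $\omega_1$ at $y$ follows from $\omega_1=\omega+\omega_2$.
\end{proof}

\subsection{Annuli over an arbitrary base}

\begin{thm}\label{annulus}
Let $R$ be an $O$-algebra, let $c\in R$ be invertible in $R[1/\pi]$, and let $B=R[t,t']/(tt'-c)$. Then
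$$
\big(\cH^j(R)\oplus\cH^{j-1}(R)\wedge\dlog t\big)\otimes_RB\xrightarrow{\ \sim\ }\cH^j(B).
$$
\end{thm}

\begin{proof}
The $R$-module $B$ is free, with basis the $t^n$ for $n\geq0$ and the $(c/t)^n$ for $n>0$. By (\ref{fiber}) we may assume that $R=K^\circ$ for a valued field $K$, and by \ref{ball} that $K$ is complete. Then $D=\cM(B)$ is the annulus $|c|\leq|t|\leq1$.

We claim that $H^i(D,\cB^j)=0$ for $i>0$. Suppose that $\alpha$ is a nonzero class. By continuity of cohomology and Zorn's lemma, there is a minimal closed subset $Z\subset D$ with $\alpha|_Z\neq0$. It has at least two points. So there are an irreducible $q\in K[t]$, a real number $r$ and points $z_1,z_2\in Z$ with $|q(z_1)|<r<|q(z_2)|$. The points over the Gauss point of radius $r$ form the Shilov boundary of $\{|q|\leq r\}$. Over an algebraic closure this set is a union of discs around the roots of $q$, and the Galois group permutes these discs transitively. So there is only one such point $y$. If $q'=0$, we replace $q$ by $q+\varepsilon t$ with $\varepsilon\neq0$ small. This changes neither $U=\{|q|<r\}$ nor $\{|q|\leq r\}$.

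The sets $Z_1=Z\cap(U\cup\{y\})$ and $Z_2=Z\setminus U$ are proper closed subsets of $Z$, so $\alpha$ vanishes on both. They cover $Z$ and meet at most in $y$. By Mayer-Vietoris, $i=1$ and $\alpha|_Z$ is the boundary of a germ $\omega\in\cB^j_y$. By \ref{cauchy} this germ is the difference of sections over $Z_1$ and $Z_2$. So $\alpha|_Z=0$, a contradiction.

Since $\cA^j=\cB^j[1/\pi]$, the claim shows that $\cT^j$ has no higher cohomology and that $H^0(D,\cA^j)\ra H^0(D,\cT^j)$ is onto. As $D$ is connected, $H^0(D,\cA^j)$ consists of the forms $\eta/g$, where $\eta\in\Omega^j_{K[t^{\pm1}]}$ and $g\in K[t]$ has no zero on $D$. The function $1/g$ is a uniform limit on $D$ of Laurent polynomials, so $\Omega^j_{K[t^{\pm1}]}\ra H^0(D,\cT^j)$ is already onto. Apply \ref{gauss} (i) at the radii $1$ and $|c|$. It shows that $\sum t^n(\theta_n+\theta'_n\wedge\dlog t)$ lies in the kernel if and only if
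$$
\max(\|\theta_n\|,\|\theta_n'\|)\cdot\max(1,|c|^n)<1\quad\text{for all }n.
$$
By \ref{ball}, the kernel is thus $\fm\,(\Omega^j_{R}\oplus\Omega^{j-1}_{R}\wedge\dlog t)\otimes_RB$.
\end{proof}

\begin{cor}\label{poly}
For every $O$-algebra $Z$, the map $Z\ra Z[s]$ satisfies base change.
\end{cor}

\begin{proof}
For a valued field $L$, the ring $L^\circ[t^{\pm1}]$ is acyclic by \ref{annulus} with $c=1$. Two copies of its spectrum cover $\Spec L^\circ[s]$. Now use \ref{etale} and \ref{criterion}.
\end{proof}

\subsection{Algebraically closed fields}

\begin{prop}\label{closed}
If $T$ is the valuation ring of an algebraically closed valued field, then $O\ra T$ satisfies base change.
\end{prop}

\begin{proof}
By composition and passage to the limit, it suffices to treat $K^\circ\ra K'^\circ$, where $K\subset K'$ are algebraically closed valued fields and $K'/K$ has transcendence degree one. By \ref{GR}, the module $\Omega^1_{K'^\circ/K^\circ}$ is flat of rank at most one, and we have an exact sequence
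$$
0\lra\Omega^*_{K^\circ}\otimes_{K^\circ}K'^\circ\lra\Omega^*_{K'^\circ}\lra\Omega^{*-1}_{K^\circ}\otimes_{K^\circ}\Omega^1_{K'^\circ/K^\circ}\lra0.
$$
So $\Omega^*_{K'^\circ}$ is flat over $\Omega^*_{K^\circ}$.

Any finite subset of $K'^\circ$ lies in a finitely generated $K^\circ$-subalgebra $A$ whose generic fiber is a smooth curve. By the stable modification theorem \cite[Th.~1.5]{Tem10}, $\Spec A$ has a proper modification which is a semistable curve over $K^\circ$. The $K'^\circ$-point lifts to this modification. Since $K'^\circ$ is strictly henselian, it lifts further to any \'etale neighborhood of its center. Hence $K'^\circ$ is a filtered colimit of algebras $Z_\lambda$, each \'etale over some $K^\circ[t,t']/(tt'-c)$ with $c\neq0$.

Let $K^\circ\ra L^\circ$ be as in \ref{criterion}, and $R'=L^\circ\otimes_{K^\circ}K'^\circ$. Then $\Omega^*_{R'}$ is $O$-flat. Apply \ref{annulus} and \ref{etale} to the $L^\circ\otimes_{K^\circ}Z_\lambda$ and pass to the colimit. We find that $\cH^j(R')$ is concentrated in degree $0$, and that it is the quotient of $\Omega^j_{R'}[1/\pi]$ by a submodule generated by elements of $\fm\,\Omega^j_{R'}$ and of $\fm\,\Omega^{j-1}_{R'}\wedge\dlog t$, for various $t\in K'^\times$. By \ref{ball} we have $\fm\dlog t\subset\fm\,\Omega^1_{K'^\circ}$. So this submodule is $\fm\,\Omega^j_{R'}$, and $R'$ is acyclic.
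\end{proof}

\section{Tensor products of valuation rings}\label{sec5}

In this section we fix $j$ and write $\cH=\cH^j$. We compute $\cH$ in the rh topology, by \ref{rhcomp}.

\subsection{Two kinds of thickenings}

\begin{nota}
Let $S$ be an $O$-algebra, let $\fa,J\subset S$ be finitely generated ideals, and let $n,b\geq1$. For an $S$-algebra $B$, let $\fa^{1/n}B$ be the ideal generated by the $f\in B$ with $f^n\in\fa B$. Set
\begin{align*}
\cH_{1/n}(S,\fa)&:=\overline{R\Gamma_{\rh}\big(\Spec S,\ B\mapsto\Omega^j_{B/\fa^{1/n}B}\big)},\\
\cH_{(b)}(S,J)&:=\overline{R\Gamma_{\rh}\big(\Spec S,\ B\mapsto\Omega^j_B/J^b\Omega^j_B\big)}.
\end{align*}
\end{nota}

Both sheaves are quotients of $\Omega^j$. So a map between two such sheaves, compatible with $\Omega^j$, is unique if it exists, and its existence can be checked on valuation rings.

\begin{lem}\label{thick}
\begin{enumerate}[{\normalfont (i)}]
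\item We have $\varinjlim_n\cH_{1/n}(S,\fa)=\cH(S/\fa)$.
\item Let $S\ra S'$ be a map and $J\subset S'$ a finitely generated ideal. Suppose that $\fa W\subset J^{n(b+1)}W$ for every valuation ring $W$ over $S'$. Then there is a pullback map $\cH_{1/n}(S,\fa)\ra\cH_{(b)}(S',J)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) At a valuation ring $W$, the colimit of the sheaves has stalk $\Omega^j_{W/\sqrt{\fa W}}$. Since $W/\sqrt{\fa W}$ is zero or a valuation ring, this is also the stalk of the sheaf of complexes $B\mapsto R\Gamma_{\rh}(\Spec B/\fa B,\Omega^j)$.

(ii) The ideal $JW$ is principal, so $\fa^{1/n}W\subset J^{b+1}W$. The kernel of $\Omega^*_W\ra\Omega^*_{W/\fa^{1/n}W}$ is generated by $\fa^{1/n}W$ and its differentials, so it lies in $J^b\Omega^*_W$.
\end{proof}

\subsection{Koszul complexes}
The next lemma is in the spirit of the Koszul complex proofs of the Brian\c{c}on-Skoda theorem, cf.\ \cite{LT81}. What matters is that the exponent only depends on the number of generators. We write $u^b=(u_1^b,\dots,u_r^b)$.

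\begin{lem}\label{koszul}
Let $J=(u_1,\dots,u_r)\subset S$ and $b\geq1$. There is a map $\theta$ such that, in the sequence
$$
\cH(S)\lra\cH_{(2^rb)}(S,J)\xrightarrow{\ \theta\ }\cH(S)\otimes_S\Kos(u^b)\lra\cH_{(b)}(S,J),
$$
the two composites of consecutive arrows are the natural maps.
\end{lem}

\begin{proof}
Let $\cK_b=\Omega^j\otimes_S\Kos(u^b)$, a complex of rh sheaves in degrees $[-r,0]$. Its $H^0$ is $\Omega^j/J^b\Omega^j$, as one checks on valuation rings.

We claim that the transition map $\cK_{2b}\ra\cK_b$ is zero on the cohomology sheaves of negative degree. Consider the stalk at a valuation ring $W$, where we may assume that $JW=u_1W$. In negative degrees the transition map is divisible by $u_1^b$. If $u_1=0$ in $W$ we are done. Otherwise, as $\Omega^j_W$ is torsion-free, the image of a cycle is $u_1^b$ times a cycle. This is a boundary, because $u_1^b$ kills the homology of $\cK_b$.

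Consider complexes whose cohomology lies in a fixed range of $r$ consecutive degrees. A composite of $r$ maps between them, each zero on cohomology, is zero in the derived category. So $\tau_{<0}\cK_{2^rb}\ra\cK_b$ is zero, and $\cK_{2^rb}\ra\cK_b$ factors through $H^0(\cK_{2^rb})$. This gives $\theta$ and the first compatibility. The second composite comes from a map between two quotients of $\Omega^j$ compatible with $\Omega^j$, so it is the natural one.
\end{proof}

\subsection{Taylor expansions}
Let $L$ be a valued field which is finitely generated over $C$, of transcendence degree $e$, and let $V=L^\circ$. Choose an algebraically closed and spherically complete valued extension $L'$ of $L$, and put
$$
T=L'^\circ,\qquad S=V\otimes T,\qquad I=\ker(S\ra T),\qquad P=T[s_1,\dots,s_e].
$$

\begin{lem}\label{taylor}
Let $N\geq2$. Every finite subset of $S/I^N$ lies in the image of an injective map of $T$-algebras $P/(s)^N\ra S/I^N$ which sends the $s_i$ into $I/I^N$.
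\end{lem}

\begin{proof}
By \ref{GR}, the module $F=I/I^2=\Omega^1_V\otimes_VT$ is torsion-free of rank $e$. The surjection $\Sym^kF\ra I^k/I^{k+1}$ becomes bijective after inverting $\pi$, because $L\otimes_CL'$ is essentially smooth over $L'$. Its source is flat, so it is bijective. Thus $I/I^N\ra F$ is a surjection of torsion-free modules of finite rank.

Such a surjection splits over $T$. We recall the classical argument, cf.\ \cite{Kap52}. The sections over $L'$ form a finite dimensional affine space. Those which map a given finitely generated, hence free, submodule of $F$ into $I/I^N$ form a nonempty coset of a $T$-submodule. These cosets have the finite intersection property. Since $L'$ is spherically complete, a finite dimensional $L'$-vector space is a linearly compact $T$-module. So the cosets have a common point.

A splitting induces an isomorphism $\Sym F/\Sym^{\geq N}F\cong S/I^N$. To conclude, write $F$ as the filtered union of its free submodules of rank $e$.
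\end{proof}

\begin{lem}\label{reduction}
Let $I_1\subset I$ be a finitely generated ideal. There are $u_0,\dots,u_e\in I$, and $w\in S$ mapping to a unit of $T$, such that $I_1W\subset(u_0,\dots,u_e)W$ for every valuation ring $W$ over $S[1/w]$.
\end{lem}

\begin{proof}
Enlarging $I_1$, we may assume that it is generated by the kernel $I_0=(y_1,\dots,y_l)$ of $S_0=V_0\otimes T\ra T$, for a finitely generated $O$-subalgebra $V_0\subset V$. Let $Z\subset\bbP^{l-1}_{S_0}$ be the blow-up of $I_0$. It is flat of finite type over the valuation ring $T$, and its generic fiber has dimension $\leq e$. So its special fiber has dimension $\leq e$ as well.

Let $\fn\subset S_0$ be the preimage of the maximal ideal of $T$. The fiber $Z_\fn$ is projective of dimension $\leq e$ over the infinite residue field of $T$. So there are $T$-linear combinations $u_0,\dots,u_e$ of the $y_i$ which, as sections of $\cO_Z(1)$, have no common zero on $Z_\fn$. By properness they have no common zero over $S_0[1/w]$, for some $w\notin\fn$. Let $W$ be a valuation ring over $S[1/w]$ with $I_0W\neq0$. Then $\Spec W$ lifts to $Z$, and therefore the $u_i$ generate $I_0W$.
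\end{proof}

\subsection{Descent along the graph}

\begin{proof}[Proof of Theorem \ref{thm3}]
By passage to the limit we may assume that $L$ is finitely generated over $C$. We keep the notation of the previous subsection. For an $O$-algebra $B$, write $B_*=K^\circ\otimes B$, and put $R=V_*$. As $T$ is faithfully flat over $V$, we may check that $R$ is acyclic after applying $\otimes_VT$. Set
$$
b=2^{e+1},\qquad a=2^eb .
$$

\emph{Step 1: the polynomial ring.} By \ref{closed} and \ref{poly}, the ring $P_*$ is acyclic. The sequence $s^b$ is regular on $\Omega^j_{P_*}$, with $O$-flat quotient. So $\cH(P_*)\otimes_{P_*}\Kos(s^b)$ is the module $\Omega^j_{P_*}/(s^b)\otimes C/\fm$ in degree $0$, and \ref{koszul} gives a factorization
\begin{equation}\label{step1}
\cH_{(a)}(P_*,(s))\lra\Omega^j_{P_*}/(s^b)\otimes C/\fm\lra\cH_{(b)}(P_*,(s)).
\end{equation}

\emph{Step 2: restriction to the graph.} By \ref{closed} we have $\cH^*(S_*)=\cH^*(R)\otimes\Omega^*_T$. Projecting onto the summand with $\Omega^0_T$, we get an $S_*$-linear map
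$$
\rho:\cH(S_*)\lra\cH(R)\otimes T\lra\cH(R)\otimes_VT .
$$
Let $u_0,\dots,u_e\in I$, and let $w\in S$ map to a unit of $T$. The target of $\rho$ is a complex of $S_*/IS_*$-modules, so $\rho$ factors through $\cH(S_*)[1/w]\otimes_{S_*}\Kos(u)$. By \ref{etale} and \ref{koszul} it therefore factors as
\begin{equation}\label{step2}
\cH(S_*)\lra\cH_{(b)}(S_*[1/w],(u))\xrightarrow{\ \rho'\ }\cH(R)\otimes_VT .
\end{equation}

\emph{Step 3: approximation.} Let $A=O[x_1,\dots,x_m]\ra V$ be a map which kills a finitely generated ideal $\fa$, and let $f:A\ra S$ be the induced map. Given $n\geq1$, put $N=n(a+1)$. By \ref{taylor} there are a map $g:A\ra P$, a map of $T$-algebras $h:P\ra S$ and a finitely generated ideal $I_1\subset I$ such that
$$
g(\fa)\subset(s)^N,\qquad h(s_i)\in I_1,\qquad h\circ g\equiv f \pmod{I_1^N}.
$$
The first inclusion comes from the injectivity in \ref{taylor}. Choose $u$ and $w$ for $I_1$ as in \ref{reduction}.

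\emph{Step 4: vanishing and surjectivity.} Let $\alpha\in H^i\cH(R)$. It comes from $(A/\fa)_*$ for some $A$ and $\fa$ as above. By \ref{thick} (i) it then comes from a class
$$
\tilde\alpha\in H^i\cH_{1/n}(A_*,\fa).
$$
Let $\fb$ be the kernel of the multiplication map $A\otimes A\ra A/\fa$. The two pullbacks of $\tilde\alpha$ to $\cH_{1/n}((A\otimes A)_*,\fb)$ have the same image in $\cH((A/\fa)_*)$. By \ref{thick} (i) again, we may increase $n$ so that they are equal.

Now make the choices of Step 3 for this $n$. The map $(f,h\circ g):A\otimes A\ra S$ sends $\fb$ into $I_1^N$. By \ref{thick} (ii) we obtain
$$
f^*\tilde\alpha=h^*g^*\tilde\alpha\quad\text{in } H^i\cH_{(b)}(S_*[1/w],(u)).
$$
The left side is the image of $\alpha$, so $\rho'$ sends it to $\alpha\otimes1$. On the right side, $g^*\tilde\alpha$ is defined in $H^i\cH_{(a)}(P_*,(s))$, and $h^*$ factors through $H^i\cH_{(b)}(P_*,(s))$. By (\ref{step1}), the right side is thus zero if $i\neq0$, and comes from $\Omega^j_{S_*}\otimes C/\fm$ if $i=0$. Applying $\rho'$, we find that $\alpha\otimes1=0$ if $i\neq0$, and that $\alpha\otimes1$ comes from $(\Omega^j_R\otimes C/\fm)\otimes_VT$ if $i=0$.

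\emph{Step 5: injectivity.} Let $\omega\in\Omega^j_R\otimes C/\fm$ have zero image in $H^0\cH(R)$. For suitable $A$, $\fa$ and $n$, it lifts to an element $\tilde\omega\in\Omega^j_{A_*}\otimes C/\fm$ which vanishes in $H^0\cH_{1/n}(A_*,\fa)$. Make the choices of Step 3. Then $g^*\tilde\omega$ vanishes in $H^0\cH_{(a)}(P_*,(s))$. By (\ref{step1}) it is zero modulo $(s^b)$, so $h^*g^*\tilde\omega$ is zero modulo $I$. The maps $h\circ g$ and $f$ are congruent modulo $I^2$, so they induce the same map on forms modulo $I$. Hence $f^*\tilde\omega$ is zero modulo $I$, and $\omega\otimes1=0$ in $(\Omega^j_R\otimes C/\fm)\otimes_VT$.
\end{proof}

\section{Finiteness and duality}\label{sec6}

\subsection{Analytic forms}
Let $X$ be a connected smooth projective $C$-variety of dimension $d$. For any proper model $\cX$ of $X$ we have $X^{\an}=\cM(\cX)$. This space has cohomological dimension at most $d$ \cite[\S 3.2]{Ber90}.

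Let $x\in X^{\an}$, and let $\widehat{k(x)}$ be its completed residue field. The seminorm of the finite dimensional space $\Omega^j_{k(x)}$ extends by continuity to $\Omega^j_{k(x)}\otimes_{k(x)}\widehat{k(x)}$, and this defines $\|\eta\|_x$ for an analytic germ $\eta$. In an algebraic basis of forms, $\eta$ differs from an algebraic germ by a form whose coefficients are as small as we like at $x$. Consequently \ref{usc} holds for analytic forms, and
$$
\Omega^j_{X^{\an}}/\Omega^{j,\oo}=\cT^j .
$$
Together with GAGA this gives
\begin{equation}\label{three}
\fm\otimes M^j(X)=M^j(X),\qquad C\otimes M^j(X)=R\Gamma(X,\Omega^j),\qquad\overline{M^j(X)}=\cH^j(\cX).
\end{equation}

\begin{rmrk}\label{test}
Any complex $N$ sits in an exact triangle $\fm\otimes N\ra C\otimes N\ra\overline{N}$. So a map between complexes with $\fm\otimes N=N$ is an isomorphism as soon as it induces isomorphisms on $C\otimes N$ and on $\overline{N}$.
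\end{rmrk}

\subsection{Semistable models}\label{semistablesec}
By a \emph{semistable} model we mean an $O$-scheme which is \'etale locally \'etale over a ring
$$
B=O[t_0,\dots,t_r,t_{r+1}^{\pm1},\dots,t_d^{\pm1}]/(t_0\cdots t_r-c),\qquad c\in O\setminus\{0\}.
$$
In such a chart, $\Omega^1_{\log}$ is free on $\dlog t_1,\dots,\dlog t_d$.

\begin{proof}[Proof of Theorem \ref{thm2}]
The ring $B$ is obtained from $O$ by $d$ extensions as in \ref{annulus}. Each of them adjoins a unit, or splits $c$ or a previous variable into a product of two variables. By induction $\cH^j(B)=\Omega^j_{B,\log}\otimes C/\fm$. By \ref{etale}, the same formula holds on every affine open of $\cX$. Zariski descent gives $\cH^j(\cX)=R\Gamma(\cX,\Omega^j_{\log}\otimes C/\fm)$, compatibly with the maps from $R\Gamma(X,\Omega^j)$. The theorem follows by taking the fibers of these maps, cf.\ (\ref{three}).
\end{proof}

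\subsection{The K\"unneth formula}
Set $M(X)=\bigoplus_jM^j(X)[-j]$. The wedge product makes it a commutative algebra without unit in the derived category of $O$-modules.

\begin{proof}[Proof of Theorem \ref{thm1} (ii)]
We apply \ref{test} to the exterior product
$$
\kappa:M(X)\otimes^LM(Y)\lra M(X\times Y).
$$
After tensoring with $C$, it is the K\"unneth isomorphism for Hodge cohomology.

By the K\"unneth formula for compact Hausdorff spaces, the source of $\kappa$ is the cohomology of the $O$-flat sheaf $\Omega_X^{*,\oo}\boxtimes_O\Omega_Y^{*,\oo}$ on the topological product $X^{\an}\times Y^{\an}$. After applying $\otimes\, C/\fm$, the stalk of this sheaf at $(x,y)$ is
$$
\Omega^*_{k(x)^\circ}\otimes\Omega^*_{k(y)^\circ}\otimes C/\fm=\Omega^*_{k(x)^\circ\otimes k(y)^\circ}\otimes C/\fm,
$$
by (\ref{stalk}). The fiber of $\mu:(X\times Y)^{\an}\ra X^{\an}\times Y^{\an}$ over $(x,y)$ is $\cM(k(x)^\circ\otimes k(y)^\circ)$. So the stalk of $R\mu_*\cT^*$ is $\cH^*(k(x)^\circ\otimes k(y)^\circ)$. By Theorem \ref{thm3} the natural map between these two stalks is an isomorphism. Hence so is $\overline\kappa$.
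\end{proof}

\subsection{The trace map and cycle classes}

\begin{lem}\label{serre}
The Serre trace $H^d(X,\Omega^d)\ra C$ maps $H^d(X^{\an},\Omega^{d,\oo})$ into $\fm$.
\end{lem}

\begin{proof}
For $X=\bbP^d$ this follows from Theorem \ref{thm2}. In general, choose a finite generically \'etale map $f:X\ra\bbP^d$. The Serre trace of $X$ is obtained from that of $\bbP^d$ through the trace map $f_*\Omega^d_X\ra\Omega^d_{\bbP^d}$. As $f^{\an}$ is a finite map, it suffices to show that this trace map sends $f^{\an}_*\Omega^{d,\oo}$ into $\Omega^{d,\oo}$.

Let $x\in\bbP^{d,\an}$. If $x$ lies over the generic point, the required bound follows from \ref{trace} by continuity. If not, then $\Omega^d_{k(x)}=0$, and every $d$-form has seminorm $0$ at $x$.
\end{proof}

Since $M^d(X)$ is concentrated in degrees $\leq d$, we get a map $\tr:M(X)\ra O[-2d]$. Define
$$
p_{2*}:=(\tr\otimes\id)\circ\kappa^{-1}:M(X\times Y)\lra M(Y)[-2d].
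$$
It is $M(Y)$-linear, and after tensoring with $C$ it is the usual pushforward.

\begin{nota}\label{cycle}
Let $Y$ be smooth and let $Z\subset Y$ be an integral closed subscheme of codimension $r$. The Gersten resolution of the Milnor $K$-sheaf \cite{Ker09} gives a class $[Z]\in H^r_Z(Y,\cK^M_r)$. Its image under $\dlog$ is the Hodge class of $Z$, for a suitable normalization of signs. Let $\Omega^{r,\circ}$ be the sheaf of analytic forms of seminorm $\leq1$. It contains the logarithmic forms, so by pulling back along $Y^{\an}\ra Y$ we obtain
$$
\delta_Z\in H^r_{Z^{\an}}(Y^{\an},\Omega^{r,\circ}).
$$
The sheaves $\Omega^{*,\oo}$ and $\cT^*$ are modules over $\Omega^{*,\circ}$. So $\delta_Z$ acts on $M(Y)$ and on $\overline{M(Y)}$ when $Y$ is projective.
\end{nota}

\subsection{The action of the diagonal}
Put $M=M(X)$. Let $\Delta\subset X\times X$ be the diagonal and $\delta=\delta_\Delta$. Define
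$$
\Theta:M\lra M,\qquad a\longmapsto p_{2*}(\delta\cdot p_1^*a).
$$

\begin{prop}\label{theta}
The map $\Theta$ is an isomorphism.
\end{prop}

\begin{proof}
The diagonal acts as the identity on Hodge cohomology. By \ref{test}, it is enough to show that $\Theta$ is the identity on $H^*(\overline{M})=H^*(X^{\an},\cT^*)$.

Let $a$ be a class in this group. By (\ref{stalk}), the restriction to $\Delta^{\an}$ of the sheaf $\cT^*$ of $X\times X$ is the sheaf $\cT^*$ of $X$. So $p_1^*a$ and $p_2^*a$ have the same restriction to $\Delta^{\an}$. As $\delta$ has support in $\Delta^{\an}$, we get $\delta\cdot p_1^*a=\delta\cdot p_2^*a$.

For $\varepsilon\in\fm$, the class $\varepsilon\delta$ lies in $H^{2d}(M(X\times X))$. Its pushforward is an element of $H^0(X^{\an},\Omega^{0,\oo})=\fm$. Computing over $C$, we see that it equals $\varepsilon$. Therefore
$$
\Theta(\varepsilon a)=p_{2*}(\varepsilon\delta\cdot p_2^*a)=p_{2*}(\varepsilon\delta)\cdot a=\varepsilon a .
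$$
Finally, $H^*(\overline{M})=\fm H^*(\overline{M})$ by (\ref{three}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} (i) and (iii)]
Let $\varepsilon\in\fm$, and set $\gamma=\kappa^{-1}(\varepsilon\delta)\in H^{2d}(M\otimes^LM)$. Then $\varepsilon\Theta$ is the map $a\mapsto(\tr\otimes\id)(\gamma\cdot(a\otimes1))$.

The complex $M$ is a filtered colimit of perfect complexes. So $\gamma$ comes from $M\otimes^LQ$ for a perfect complex $Q$ mapping to $M$, and $\varepsilon\Theta$ factors through $Q$. By \ref{theta}, so does multiplication by $\varepsilon$. The ring $O$ is coherent, so the modules $H^i(Q)$ are finitely presented. This proves (i).

Write $M^\vee=R\Hom_O(M,O)[-2d]$. The trace pairing defines $\varphi:M\ra M^\vee$, which is the direct sum of the maps in (iii) up to shifts. Contraction with the first factor of $\gamma$ defines $\psi:M^\vee\ra M$. We have $\psi\circ\varphi=\varepsilon\Theta$. The composite $\varphi\circ\psi$ is the transpose of $\varepsilon\Theta'$, where $\Theta'$ is defined like $\Theta$ with the two factors exchanged. Both $\Theta$ and $\Theta'$ are isomorphisms by \ref{theta}. So $\varepsilon$ kills the kernel and the cokernel of $H^*(\varphi)$. As $\varepsilon$ is arbitrary, this proves (iii).
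\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
The stalk of $\cO/\fm\cO^+$ at a point of $X^{\ad}$ is the quotient of the completed residue field by its topologically nilpotent elements. So this sheaf is the pullback of $\cT^0$ along $X^{\ad}\ra X^{\an}$. This pullback preserves cohomology \cite[\S 8]{Hub96}. Coherent cohomology is also the same on both spaces. Hence $\fm\otimes H^i(X^{\ad},\cO^+)=H^i(M^0(X))$. The property of being almost finitely presented is invariant under almost isomorphisms, so we conclude by Theorem \ref{thm1} (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The submodule $\Lambda^{i,j}$ spans $H^i(X,\Omega^j)$ by (\ref{three}). By Theorem \ref{thm1} (i), it is contained in a finitely generated $O$-submodule. So it defines a norm.

A finitely presented $O$-module has projective dimension at most $1$. Hence $\fm$ kills $\Ext^k_O(H,O)$ for $k\geq2$ whenever $H$ is almost finitely presented. It follows that $\fm$ kills the cokernel of
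$$
H^{i-d}\big(R\Hom_O(M^{d-j}(X),O)\big)\lra\Hom_O\big(H^{d-i}(M^{d-j}(X)),O\big)=\Hom_O(\Lambda^{d-i,d-j},O).
$$
By Theorem \ref{thm1} (iii), Serre duality thus identifies $\Lambda^{i,j}$ with $\fm\Hom_O(\Lambda^{d-i,d-j},O)$. This is the open unit ball of the dual norm.

Finally, by \ref{cycle} a subvariety $Z\subset X\times Y$ acts on integral Hodge cohomology by $a\mapsto p_{2*}(\delta_Z\cdot p_1^*a)$. This lifts its usual action on Hodge cohomology, which therefore maps the submodules $\Lambda$ of $X$ into those of $Y$.
\end{proof}

\end{document}
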